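\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cost}{cost}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Probabilistic Dimension Reduction in $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every $n$-point subset of $\ell_1$ has a random embedding into $\ell_1^N$ that never
contracts a distance and stretches every distance by $O(\sqrt{\log n/\log N})$ in expectation.
This holds for all dimensions $N$ between $\log^2 n$ and $\exp((\log n)^{1/3-o(1)})$, and it is
optimal up to a constant factor throughout this range. Thus the lower bound of Brinkman and
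Charikar gives the true trade-off between dimension and expected distortion, for arbitrary point
sets. In polylogarithmic dimension, the optimal expected distortion is
$\Theta(\sqrt{\log n/\log\log n})$.

Embeddings of this kind reduce the dimension of $k$-medians clustering, for all $k$ at once, and of
any other problem that minimizes a sum of distances.
\end{abstract}

\section{Introduction}

Many problems on a dataset $X$ ask for a clustering, a matching, a tree or a tour that minimizes a
sum of distances. To move such a problem to a space of low dimension, we need two things from the
map. No solution should become cheaper, and the optimal solution should not become much more
expensive. The following notion, in the spirit of Bartal~\cite{Bar96}, provides both without
reference to a particular problem.

\begin{definition}\label{def:prob}
A random map $F\colon X\to\ell_1^N$ is a \emph{probabilistic embedding} of a metric space $(X,d)$
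with distortion $D$ if, for all $x,y\in X$,
$$\|F(x)-F(y)\|_1\ge d(x,y)\ \text{ always},\qquad\text{and}\qquad
\E\|F(x)-F(y)\|_1\le D\cdot d(x,y).$$
\end{definition}

\paragraph{Dimension reduction.}
In Euclidean space, $O(\log n/\eps^2)$ dimensions preserve all distances within
$1+\eps$~\cite{JL84}. Makarychev, Makarychev, and Razenshteyn~\cite{MMR19} showed that
$O(\log(k/\eps)/\eps^2)$ dimensions suffice for $k$-means and $k$-medians. Their map distorts some
distances, and they control the resulting error in expectation. We ask what control in expectation
can achieve in $\ell_1$, the other standard setting for $k$-medians.

Brinkman and Charikar~\cite{BC05} proved that $\ell_1$ has no Johnson--Lindenstrauss lemma: some
$n$-point subsets need distortion $\Omega(\sqrt{\log n/\log N})$ in $\ell_1^N$. For general sets in
low dimension, the best published upper bound that we know of is $O(\sqrt{\log n})$. It is obtained
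by passing through Euclidean space~\cite{ALN08,CNR24}, and it does not improve as $N$ grows beyond
$\log n$.

\paragraph{Our result.}
We close this gap for probabilistic embeddings in a wide range of dimensions.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large and $N\ge\ln^2 n$. Every $n$-point subset of $\ell_1$ has a
probabilistic embedding into $\ell_1^N$ with distortion
$$O\left(\sqrt{\frac{\log n}{\log N}}+(\log n)^{1/3}(\log\log n)^{2/3}\right).$$
\end{theorem}

The first term cannot be improved, because the Brinkman--Charikar bound extends to probabilistic
embeddings (Appendix~\ref{sec:lower}).

\begin{theorem}\label{thm:lower}
For all $n,N\ge 8$, some subset of $\ell_1$ with at most $n$ points requires distortion
$\Omega(\sqrt{\log n/\log N})$ in every probabilistic embedding into $\ell_1^N$.
\end{theorem}

Hence the optimal distortion is $\Theta(\sqrt{\log n/\log N})$ whenever
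$$\ln^2 n\le N\le\exp\bigl((\ln n)^{1/3}/(\ln\ln n)^{4/3}\bigr).$$
At the top of this range it equals $(\log n)^{1/3+o(1)}$.

Here is the consequence for $k$-medians. For a partition $\calC=(C_1,\dots,C_k)$ of $X$, let
$\cost\calC=\sum_i\min_u\sum_{x\in C_i}\|x-u\|_1$. Requiring each center to be a point of its
cluster changes the cost by a factor of at most $2$. So a probabilistic embedding with distortion
$D$ satisfies $\cost\calC\le2\cost F(\calC)$ for all partitions simultaneously, and
$\E\cost F(\calC)\le2D\cost\calC$ for each fixed partition. Therefore a $\lambda$-approximate
clustering of $F(X)$ is a $4\lambda D$-approximate clustering of $X$ in expectation. This holds for
every $k$ and under any constraints on the partition.

Theorem~\ref{thm:main} falls short of a complete solution of the dimension reduction problem in
$\ell_1$ in two ways. It bounds the expected stretch of each pair and not the largest stretch, and
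it does not reach distortions below $(\log n)^{1/3}$. Our map is also nonlinear and depends on $X$.

\begin{figure}[t]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Reference & Point sets & Dimension & Distortion & Stretch bound\\
\hline
\cite{NR13} & all & $O(n/\eps^2)$ & $1+\eps$ & worst case\\
\cite{CNR24,JL84} & all & $O(\log n)$ & $O(\sqrt{\log n})$ & worst case\\
\cite{BKL07} & series-parallel & $n^{O(1/D^2)}$ & $D$ & worst case\\
Theorem~\ref{thm:main} & all & $n^{O(1/D^2)}+O(\log^2 n)$ & $D\ge(\log n)^{1/3+o(1)}$ & expected\\
\hline
\end{tabular}
\caption{Upper bounds for dimension reduction in $\ell_1$. The lower bound on the dimension is
$n^{\Omega(1/D^2)}$.}
\label{fig:prior}
\end{figure}

\paragraph{Related work.}
Figure~\ref{fig:prior} lists earlier upper bounds. The closest one is due to Brinkman, Karagiozova,
and Lee~\cite{BKL07}, who matched the Brinkman--Charikar bound for series-parallel metrics. We take
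from that setting the idea of letting the slope of a random function follow a random walk across
scales. Lee and Naor~\cite{LN04} and Regev~\cite{Reg13} gave other proofs of the lower bound, and
our appendix adapts the first of these.

Linear maps perform poorly in $\ell_1$ in the worst case~\cite{CS02}. Cauchy
projections~\cite{Ind06} rarely contract a distance, but their expected stretch is infinite;
see~\cite{LWY21} for more on oblivious sketches. Recently, Reis and Rothvoss~\cite{RR26} obtained
linear-size sparsifiers for subspaces of $\ell_1$, and the preprint~\cite{OAI26} gives dimension
$n^{o(1)}$ at constant distortion in $\ell_p$ for $1<p<\infty$.

Our single-scale statement, Lemma~\ref{lem:lip}, is a form of the theorem of Arora, Rao, and
Vazirani~\cite{ARV09} with a local growth guarantee of the type proved by Chang, Naor, and
Ren~\cite{CNR24}. We give a short direct proof of the form that we need. Weighting scales by local
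growth is the measured descent method of Krauthgamer, Lee, Mendel, and Naor~\cite{KLMN05}.

\subsection{Proof Overview}

It suffices to construct one random coordinate $f\colon X\to\R$ and take independent copies. Call
$|f(x)-f(y)|/d(x,y)$ the slope of $f$ on the pair $x,y$. We need the expected slope to be $O(1)$.
We also need it to be $\Omega(1/D)$ after truncation at $n^{O(1/D^2)}$, since the truncation level
determines the number of copies.

\medskip\noindent\textbf{One scale.}
Say that $X$ has growth $\kappa$ at a point and a scale if enlarging the ball by a constant factor
multiplies its size by $e^{\kappa}$. At every point, the growths over all scales add up to
$O(\log n)$. At a scale with growth $\kappa$, there is a random function with Lipschitz constant
$O(\sqrt\kappa/D)$ that has slope $\Omega(1/D)$ on the pairs of that scale. If we add these
functions with random signs, the expected slope is $\sqrt{\log n}/D$. This is too large when
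$D\ll\sqrt{\log n}$.

\medskip\noindent\textbf{Reweighting the cube.}
View $X$ as a subset of a Boolean cube with coordinate weights $w_i$, and start from the linear
function $\sum_iw_ix_i$. After slight smoothing, an $\eps$-Lipschitz perturbation is almost linear
on small clusters. Adding it multiplies the weights on each cluster by factors $1+\beta_i$, where
$|\beta_i|\le\eps$ and $\E\beta_i=0$. Each cluster is then again a subset of a weighted cube, and
we recurse \emph{in its new metric}. The weights are positive martingales, so the expected slope
does not grow. Their second moments grow by a factor of $\exp(O(\sum\kappa/D^2))=n^{O(1/D^2)}$.

\medskip\noindent\textbf{Scales of high growth.}
This step is not available when $\kappa$ exceeds roughly $D^2$, because weights could become
negative. At such scales we add a random parity function, which is Lipschitz in expectation
regardless of the growth. Each use adds $O(1/D)$ to the expected slope, and a point meets only about
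$\log n/D^2$ such scales. The total is bounded when $D$ is slightly above $(\log n)^{1/3}$. This
explains the second term in Theorem~\ref{thm:main}.

\section{Preliminaries}

The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. We
assume that $n$ is sufficiently large and put $\Lambda=\ln n$. We fix a parameter $D$ with
\begin{equation}\label{eq:D}
\Lambda^{1/3}(\ln\Lambda)^{2/3}\le D\le\sqrt\Lambda .
\end{equation}
Let $M\in[\Lambda^4,2\Lambda^4)$ and $q\in[n,2n)$ be powers of two, and let $W=7\log_2M$. Then
$W^2/D^3\le C/\Lambda$. Powers of two may have negative exponents.

For positive weights $w\in\R^m$ and $x,y\in[0,1]^m$, let
$$d_w(x,y)=\sum_iw_i|x_i-y_i|,\qquad \ell_w(x)=\sum_iw_ix_i.$$
Every finite subset of $\ell_1$ is isometric to a subset of $(\{0,1\}^m,d_\nu)$ for some $m$ and
$\nu$; this is the usual cut decomposition. When we work in a set $Y$ with weights $w$, we write
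$B(x,r)=\{y\in Y:d_w(x,y)\le r\}$. The distance to the empty set is $+\infty$. When a pair $x,y$ is
fixed, we write $\nabla f=f(x)-f(y)$.

We use the following standard result.

\begin{lemma}[\cite{Bar96}]\label{lem:partition}
For every metric space $(Y,d)$ with at most $n$ points and every $\rho>0$, there is a random
partition of $Y$ into sets of diameter at most $\rho$ that separates each pair $x,y$ with
probability at most $C\Lambda\,d(x,y)/\rho$.
\end{lemma}

\section{Random reweighting preserves distances}

This section proves Theorem~\ref{thm:main} from Theorem~\ref{thm:step}, which describes one step of
the recursion. Theorem~\ref{thm:step} is proved in Sections~\ref{sec:scale} and~\ref{sec:linear}.

\subsection{One step of the recursion}

\begin{theorem}\label{thm:step}
Let $Y\subset\{0,1\}^m$ have at most $n$ points, let $w$ be positive weights, and let $\rho,R$ be
powers of two with $M\rho\le R\le M^7\rho$. Put $G(x)=W+\ln(|Y|/|B(x,\rho)|)$. There are jointly
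distributed random functions $g,s\colon Y\to\R$ and vectors $\beta(z)\in[-\frac12,\frac12]^m$,
$z\in Y$, such that the following hold for all $x,y,z\in Y$.
\begin{enumerate}
\item Always, $|g|+|s|\le R$ and $g$ is $\frac12$-Lipschitz with respect to $d_w$.
\item If $x,y\in B(z,\rho)$, then always
$\bigl|\nabla g-\sum_iw_i\beta_i(z)(x_i-y_i)\bigr|\le d_w(x,y)/\Lambda$.
\item For every $i$, we have $\E\beta_i(z)=0$ and $\E\beta_i(z)^2\le C\,G(z)/D^2$.
\item $\E|\nabla s|\le C\,(G(x)+G(y))\,d_w(x,y)/\Lambda$.
\item If $M\rho\le d_w(x,y)\le R$, then for every $a\in\R$,
$$\Pr\Bigl(|a+\nabla g+\nabla s|\ge\frac{d_w(x,y)}{40D}\Bigr)\ge\frac15.$$
\end{enumerate}
\end{theorem}

\subsection{A polynomial range of distances}

\begin{theorem}\label{thm:band}
There is a number $L=10e^{C\Lambda/D^2}$ with the following property. Let $X\subset\{0,1\}^m$ have
at most $n$ points, let $d=d_\nu$, and let $\Delta$ be a power of two. Then there is a random
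function $f\colon X\to\R$ such that always $|f-\ell_\nu|\le2\Delta/M$, and
\begin{align}
\E|\nabla f|&\le C\,d(x,y)&&\text{for all }x,y\in X,\label{eq:upper}\\
\E\min\{|\nabla f|,\,L\,d(x,y)\}&\ge c\,d(x,y)/D&&\text{if }\Delta/q^3\le d(x,y)\le\Delta/q.
\label{eq:lower}
\end{align}
\end{theorem}

\begin{proof}
Let $J=\lceil\Lambda/\ln M\rceil+3$, so that $J\le\Lambda$ and $JW\le C\Lambda$. We build a
hierarchy of cells with levels $0,\dots,J$. Each cell carries its own weights. The only cell of
level $0$ is $X$, with weights $\nu$. Let $\rho_0=\Delta$. For $j=0,\dots,J-1$, do the following
with fresh randomness.
\begin{enumerate}
\item[(i)] Choose $U_j\in\{4,8\}$ uniformly, and let $\rho_{j+1}=\rho_j/M^{U_j}$.
\item[(ii)] For each cell $Y$ of level $j$, with weights $w$, apply Lemma~\ref{lem:partition} to
$(Y,d_w)$ with diameter bound $\rho_{j+1}$. The parts are the cells of level $j+1$. Fix a point
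$z_P$ in each part $P$.
\item[(iii)] For each such $Y$, sample $(g,s,\beta)$ from Theorem~\ref{thm:step} with
$\rho=\rho_{j+1}$ and $R=\rho_j/M$. Give each part $P\subset Y$ the weights $w_i(1+\beta_i(z_P))$.
\end{enumerate}
Let $g_j,s_j\colon X\to\R$ agree on each cell of level $j$ with the functions sampled for that
cell. Define
$$f=\ell_\nu+\sum_{j<J}(g_j+s_j).$$
By property~1,
\begin{equation}\label{eq:tail}
\sum_{l\ge j}(|g_l|+|s_l|)\le2\rho_j/M.
\end{equation}
The case $j=0$ gives the bound on $|f-\ell_\nu|$.

\paragraph{The weights.}
Fix distinct $x,y\in X$, and abbreviate $d=d(x,y)$. Let $P_j(x)$ be the cell of level $j$ that
contains $x$, let $w^j$ be its weights, and let $r_j=d_{w^j}(x,y)$. Note that $r_j$ is defined even
if $y\notin P_j(x)$. Let $\calF_j$ contain all choices made before step (iii) of level $j$, and let
$\calF_J$ contain all choices. By property~3, the sequences $w^j_i$ and $r_j$ are martingales with
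respect to $(\calF_j)$. Also $r_{j+1}/r_j\in[\frac12,\frac32]$.

For $z\in X$, let $G_j(z)=W+\ln(|P_j(z)|/|P_{j+1}(z)|)$. This quantity is $\calF_j$-measurable and
is constant on cells of level $j+1$. It bounds the quantity $G(z)$ of Theorem~\ref{thm:step} at
level $j$, because $P_{j+1}(z)\subset B(z,\rho_{j+1})$. It also telescopes: always,
\begin{equation}\label{eq:tele}
\sum_{j<J}G_j(z)\le JW+\Lambda\le C\Lambda.
\end{equation}
By property~3, the sequence $(w_i^j)^2\exp(-C\sum_{l<j}G_l(x)/D^2)$ is a supermartingale. With
(\ref{eq:tele}), this gives $\E(w_i^J)^2\le e^{C\Lambda/D^2}\nu_i^2$. We use this value of $C$ to
define $L$. Minkowski's inequality now shows that for every stopping time $\sigma\le J$,
\begin{equation}\label{eq:moments}
\E r_\sigma=d\qquad\text{and}\qquad\E r_\sigma^2\le\E r_J^2\le Ld^2/10.
\end{equation}

\paragraph{Proof of (\ref{eq:upper}).}
Let $T\le J$ be the last level at which $x$ and $y$ share a cell. It is a stopping time. For
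$j<T$, property~2 gives
$$|\nabla\ell_{w^j}+\nabla g_j-\nabla\ell_{w^{j+1}}|\le r_j/\Lambda.$$
Sum these inequalities and use $|\nabla\ell_{w^T}|\le r_T$. If $T<J$, use property~1 for $g_T$ and
(\ref{eq:tail}) for the later levels. We get
$$|\nabla f|\le\frac32r_T+\frac1\Lambda\sum_{j<J}r_j+\frac4M\sum_{j<J}\rho_{j+1}\ONE\{T=j\}
+\sum_{j<J}|\nabla s_j|\,\ONE\{j\le T\}.$$
The first two terms have expectation at most $\frac52d$ in total. By Lemma~\ref{lem:partition},
$\E[\rho_{j+1}\ONE\{T=j\}]\le C\Lambda\,\E r_j=C\Lambda d$. So the third term has expectation at
most $CJ\Lambda d/M\le d$. For the last term, use property~4, then $r_j=\E[r_J\mid\calF_j]$, and
then (\ref{eq:tele}). Its expectation is at most
$$\frac C\Lambda\sum_{j<J}\E\bigl[(G_j(x)+G_j(y))\,r_j\bigr]
=\frac C\Lambda\,\E\Bigl[r_J\sum_{j<J}(G_j(x)+G_j(y))\Bigr]\le Cd.$$

\paragraph{Proof of (\ref{eq:lower}).}
We look for a level at which property~5 applies to the pair. Let $t_j=\log_M(\rho_j/r_j)$. Its value
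is known before $U_j$ is chosen, and $|t_{j+1}-(t_j-U_j)|\le0.1$. By assumption,
$10\le t_0\le3\ln q/\ln M$. Let $\tau$ be the first $j$ with $t_j<10$. Then
$\tau\le t_0/3.9\le J-3$ and $1.9\le t_\tau<10$. Define a stopping time $\sigma$ and an event $A$
as follows.
\begin{itemize}
\item If $t_\tau\le7$, then $\sigma=\tau$, and $A$ occurs when $U_\tau=8$.
\item If $t_\tau>7$, then $\sigma=\tau+1$, and $A$ occurs when $U_\tau=4$ and $U_{\tau+1}=8$.
\end{itemize}
Conditioning on the history before $U_\tau$ is chosen, we obtain
$\E[r_\sigma\ONE_A]\ge\E r_\tau/4=d/4$. On $A$, we have $U_\sigma=8$ and $1\le t_\sigma\le7$, that
is,
\begin{equation}\label{eq:served}
M\rho_{\sigma+1}\le r_\sigma\le\rho_\sigma/M.
\end{equation}
On $A$, we also have $t_j\ge U_j+2$, that is, $r_j\le\rho_{j+1}/M^2$, for all $j<\sigma$.

Let $S_j\in\calF_j$ be the event that $T=j$ and $r_j\le\rho_{j+1}/M^2$. By optional stopping and
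Lemma~\ref{lem:partition},
$$\E[r_\sigma\ONE_{S_j}\ONE\{j<\sigma\}]\le\E[r_j\ONE_{S_j}]\le C\Lambda d/M^2.$$
Hence the event $A'=A\cap\{\sigma\le T\}$, which belongs to $\calF_\sigma$, satisfies
$\E[r_\sigma\ONE_{A'}]\ge d/5$.

Condition on $\calF_\sigma$ and suppose that $A'$ occurs. Then $x$ and $y$ share a cell of level
$\sigma$, and (\ref{eq:served}) holds. Apply property~5 with
$a=\nabla\ell_\nu+\sum_{j<\sigma}(\nabla g_j+\nabla s_j)$. By (\ref{eq:tail}) and
(\ref{eq:served}), the levels after $\sigma$ change $\nabla f$ by at most
$4r_\sigma/M^2\le r_\sigma/(80D)$. So $|\nabla f|\ge r_\sigma/(80D)$ with conditional probability at
least $1/5$. Finally, $\min\{r,Ld\}\ge r-r^2/(Ld)$ for $r\ge0$, and so (\ref{eq:moments}) gives
\[
\E\min\{|\nabla f|,Ld\}\ge\frac{\E[\min\{r_\sigma,Ld\}\ONE_{A'}]}{400D}
\ge\frac{d/5-d/10}{400D}.\qedhere
\]
\end{proof}

\subsection{Proof of the main result}

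We first remove the restriction on $d(x,y)$ in (\ref{eq:lower}).

\begin{theorem}\label{thm:coordinate}
For every $n$-point subset $X$ of $\ell_1$, there is a random function $\varphi\colon X\to\R$ such
that for all $x,y\in X$,
$$\E|\nabla\varphi|\le C\,d(x,y)\qquad\text{and}\qquad
\E\min\{|\nabla\varphi|,\,L\,d(x,y)\}\ge c\,d(x,y)/D.$$
\end{theorem}

\begin{proof}
Represent $X$ in $(\{0,1\}^m,d_\nu)$ and fix a minimum spanning tree of $X$. Consider each integer
power $\Delta$ of $q$ for which some distance lies in $[\Delta/q^2,\Delta/q]$. Delete all
coordinates that differ across a tree edge of length at most $\Delta/q^5$. Their total weight is at
most $\Delta/q^4$. Two points at distance at most $\Delta/q^5$ are joined by a path of such edges,
so they become equal. A distance in $[\Delta/q^2,\Delta/q]$ loses at most half of its value.

Apply Theorem~\ref{thm:band} to the resulting set, and regard the result as a function $f_\Delta$ on
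$X$. Let $\varphi_\Delta(x)$ be the distance from $f_\Delta(x)+\theta$ to $2\Delta\mathbb{Z}$, where
$\theta$ is uniform in $[0,2\Delta)$. Then
$|\nabla\varphi_\Delta|\le\min\{|\nabla f_\Delta|,\Delta\}$. Define
$\varphi=\sum_\Delta\pm\varphi_\Delta$, with independent uniform signs.

Fix a pair at distance $d$. The terms with $\Delta\le d$ contribute at most $2d$ to
$|\nabla\varphi|$. The terms with $\Delta\ge q^5d$ contribute nothing. At most five terms remain,
and each contributes at most $Cd$ in expectation. This proves the upper bound.

For the lower bound, take $\Delta$ with $d\in[\Delta/q^2,\Delta/q]$. Then
$|\nabla f_\Delta|\le d+4\Delta/M\le\Delta/2$. So $|\nabla\varphi_\Delta|=|\nabla f_\Delta|$ with
probability at least $1/2$ over $\theta$. Moreover, $|\nabla\varphi|\ge|\nabla\varphi_\Delta|$ for
at least one choice of the sign of $\varphi_\Delta$. The bound now follows from (\ref{eq:lower}).
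\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D=\max\{C_0\sqrt{\Lambda/\ln N},\ \Lambda^{1/3}(\ln\Lambda)^{2/3}\}$, where the constant $C_0$
is so large that $L\le10N^{1/8}$. Then (\ref{eq:D}) holds for large $n$. Take independent copies
$\varphi_1,\dots,\varphi_N$ of the function in Theorem~\ref{thm:coordinate}. With the constant $c$
of that theorem, let
$$F=\frac{2D}{cN}\,(\varphi_1,\dots,\varphi_N).$$
Every pair has expected stretch $O(D)$. For a pair at distance $d$, the variables
$\min\{|\nabla\varphi_i|,Ld\}/(Ld)$ lie in $[0,1]$ and have mean at least $c/(LD)$. By the Chernoff
bound, $F$ contracts this pair with probability at most $\exp(-cN/(8LD))$. Since $N\ge\Lambda^2$,
we have $N/(LD)\ge\Lambda^{5/4}/10$, so this probability is less than $n^{-2}$. Thus $F$ contracts
no pair with probability at least $1/2$. Conditioning on this event at most doubles the expected
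stretch.
\end{proof}

\section{Separating points at one scale}\label{sec:scale}

In this section and the next, $Y\subset\{0,1\}^m$ and $w$ are fixed, and $d=d_w$. Fix a scale
$r>0$. We give two random functions that separate pairs at distance at least $r$ and vanish on a
prescribed set $H\subset Y$. The first needs a growth assumption and is always Lipschitz.

\begin{lemma}\label{lem:lip}
Let $k\ge1$, and let $S\subset Y$ satisfy $|B(a,r)|\le e^k|B(a,r/200)|$ for all $a\in S$. There is a
random function $h\colon Y\to[0,6\sqrt k\,r]$ that is always $150\sqrt k$-Lipschitz, vanishes on
$H$, and has the following property. If $d(x,y)\ge r$, both $x$ and $y$ are within $r/25$ of $S$,
and $d(x,H)\ge r/25$, then
$$\Pr(|\nabla h|\ge r/10)\ge1/2.$$
\end{lemma}

\begin{proof}
Let $A$ be a maximal subset of $S$ with pairwise distances greater than $r/100$. For $x\in Y$, let
$A_x=A\cap B(x,r/10)$. The balls $B(a,r/200)$ with $a\in A_x$ are disjoint. They all lie in
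$B(a_0,r)$, where $a_0$ is the center of the one with the fewest points. Hence $|A_x|\le e^k$.

The kernel $e^{-d(a,a')/r}$ is positive semidefinite, since it is a product of such kernels on
$\{0,1\}$. Let $\Gamma$ be a centered Gaussian process on $Y$ with this covariance. Put
$b=3\sqrt k$, and let $\bar\Gamma$ be $\Gamma$ truncated to $[-b,b]$. Define
\begin{align*}
u(x)&=\max\Bigl\{0,\ \max_{a\in A}\bigl[r(\bar\Gamma(a)+b)-40b\,(d(x,a)-r/20)_+\bigr]\Bigr\},\\
h(x)&=\min\{u(x),\ 50b\,d(x,H)\}.
\end{align*}
Then $0\le h\le u\le2br$, the function $h$ is $50b$-Lipschitz, and $h=0$ on $H$.

Let $x,y$ be as in the statement. In the definition of $u(x)$, the terms with $a\notin A_x$ are at
most $0$. Some $a\in A$ lies within $r/25+r/100=r/20$ of $x$, and its term is nonnegative. So $u(x)$
is the maximum of the terms with $a\in A_x$. The same holds for $y$. Let $u^*(x)$ and $u^*(y)$ be
these two maxima with $\Gamma$ in place of $\bar\Gamma$. They equal $u(x)$ and $u(y)$ except with
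probability at most $2e^k\cdot2e^{-b^2/2}<1/4$. Since $50b\,d(x,H)\ge2br$, outside this exceptional
event we have
$$\nabla h=Z,\qquad\text{where}\quad Z=u^*(x)-\min\{u^*(y),\ 50b\,d(y,H)\}.$$

Let $\zeta=(\Gamma(x)-\Gamma(y))/\varsigma$, where $\varsigma\le\sqrt2$ is the standard deviation of
the numerator. Write $\Gamma(a)=\theta(a)\zeta+\Gamma'(a)$, where $\Gamma'$ is independent of
$\zeta$ and
$$\theta(a)=\bigl(e^{-d(a,x)/r}-e^{-d(a,y)/r}\bigr)/\varsigma.$$
On $A_x$ we have $\theta\ge(e^{-0.1}-e^{-0.9})/\sqrt2>1/3$, and on $A_y$ we have $\theta<0$. Thus,
for fixed $\Gamma'$, the value $Z$ increases with $\zeta$ at rate at least $r/3$. The event
$|Z|<r/10$ therefore confines $\zeta$ to an interval of length at most $0.6$, and has probability
less than $1/4$.
\end{proof}

The second function needs no growth assumption and is Lipschitz only in expectation. It uses the
random parities of Kushilevitz, Ostrovsky, and Rabani~\cite{KOR00}.

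\begin{lemma}\label{lem:parity}
There is a random function $s\colon Y\to[-r,r]$ that vanishes on $H$ and satisfies
$\E|\nabla s|\le27\,d(x,y)$ for all $x,y\in Y$. If $d(x,y)\ge r$ and $d(x,H)\ge r/25$, then
$\Pr(|\nabla s|\ge r)\ge2/5$.
\end{lemma}

\begin{proof}
Let $Q_i$ be independent Poisson variables with means $w_i/r$, and let
$\chi(x)=(-1)^{\sum_iQ_ix_i}$. Then
$$\Pr(\chi(x)\ne\chi(y))=\tfrac12\bigl(1-e^{-2d(x,y)/r}\bigr).$$
This is at most $d(x,y)/r$, and it is at least $2/5$ when $d(x,y)\ge r$. Define
$s(x)=\chi(x)\min\{r,\,25\,d(x,H)\}$. We have
$|\nabla s|\le25\,d(x,y)+2r\ONE\{\chi(x)\ne\chi(y)\}$, which gives the first claim. If $|s(x)|=r$
and $\chi(x)\ne\chi(y)$, then $|\nabla s|\ge r$, which gives the second.
\end{proof}

\section{Locally linear perturbations}\label{sec:linear}

The distance to a vertex of the cube is an affine function on $[0,1]^m$. This lets us replace any
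Lipschitz function on $Y$ by one that is nearly affine on small balls.

\begin{lemma}\label{lem:smooth}
Let $|Y|\le n$, let $h\colon Y\to[0,\infty)$ be $\lambda$-Lipschitz with $\lambda>0$, and let
$0<\rho\le\delta/2$. There are a $\lambda$-Lipschitz function $\tilde h\colon Y\to[0,\infty)$ and
vectors $\gamma(z)\in[-\lambda,\lambda]^m$, $z\in Y$, such that
\begin{enumerate}
\item $h-2\delta\lambda\Lambda\le\tilde h\le h$;
\item $\gamma(z)=0$ whenever $h(z)=0$;
\item $\bigl|\nabla\tilde h-\sum_iw_i\gamma_i(z)(x_i-y_i)\bigr|\le5\lambda(\rho/\delta)\,d(x,y)$ for
all $x,y\in B(z,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=\delta\lambda\Lambda$. For $u\in[0,1]^m$, define the soft maximum
$$v(u)=\delta\lambda\,\ln\sum_{a\in Y}\exp\Bigl(\frac{h(a)-\lambda\,d(u,a)}{\delta\lambda}\Bigr),$$
and let $p(u)$ be the probability vector proportional to the summands. For $x\in Y$, the largest of
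the numbers $h(a)-\lambda d(x,a)$ is $h(x)$. So $h\le v\le h+\alpha$ on $Y$.

Define $\psi$ by $\psi(0)=0$ and $\psi'(t)=\min\{1,(t/\alpha-1)_+\}$. Then $\psi\ge0$ and
$t-2\alpha\le\psi(t)\le(t-\alpha)_+$. Hence $\tilde h=\psi\circ v$ satisfies item~1. Since
$\partial_id(u,a)=w_i(1-2a_i)$, we have $\partial_i\tilde h(u)=w_i\gamma_i(u)$, where
$$\gamma_i(u)=\lambda\,\psi'(v(u))\sum_{a\in Y}p_a(u)(2a_i-1)\in[-\lambda,\lambda].$$
So $\tilde h$ is $\lambda$-Lipschitz. If $h(z)=0$, then $v(z)\le\alpha$ and $\gamma(z)=0$, which is
item~2.

Suppose that $d(u,z)\le\rho$. Every ratio $p_a(u)/p_a(z)$ lies between $e^{-2\rho/\delta}$ and
$e^{2\rho/\delta}$, so $\|p(u)-p(z)\|_1\le4\rho/\delta$. Also
$|\psi'(v(u))-\psi'(v(z))|\le\lambda\rho/\alpha\le\rho/\delta$. Therefore
$|\gamma_i(u)-\gamma_i(z)|\le5\lambda\rho/\delta$. The segment from $y$ to $x$ stays within distance
$\rho$ of $z$, and integrating along it gives item~3.
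\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}

Let $r$ range over the powers of two in $[M\rho,R]$. There are at most $W$ of them. Define
$$\kappa_r(x)=1+\ln\frac{|B(x,r)|}{|B(x,r/200)|},\qquad Y_{r,k}=\{x\in Y:\kappa_r(x)\le k\}.$$
Since $r/200\ge r/2^8\ge\rho$, the logarithms split into eight telescoping sums. Thus
\begin{equation}\label{eq:kappa}
\sum_r\kappa_r(x)\le8\,G(x).
\end{equation}
Let $k^*$ be the largest power of two not exceeding $(D/(2000W))^2$. By (\ref{eq:D}), we have
$k^*\ge1$. Let $k$ range over $1,2,4,\dots,k^*$.

For each $r$ and $k$, take $h_{r,k}$ from Lemma~\ref{lem:lip} with $S=Y_{r,k}$ and $H=Y_{r,k/2}$.
Note that $Y_{r,1/2}$ is empty. Apply Lemma~\ref{lem:smooth} to $h_{r,k}$, with
$\lambda=150\sqrt k$ and $\delta=\sqrt M\rho$, to get $\tilde h_{r,k}$ and $\gamma^{r,k}$. For each
$r$, take $s_r$ from Lemma~\ref{lem:parity} with $H=Y_{r,k^*}$. With independent uniform signs
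$\epsilon_{r,k}$ and $\epsilon_r$, define
$$g=\frac1D\sum_{r,k}\epsilon_{r,k}\,\tilde h_{r,k},\qquad
\beta(z)=\frac1D\sum_{r,k}\epsilon_{r,k}\,\gamma^{r,k}(z),\qquad
s=\frac1D\sum_r\epsilon_r\,s_r.$$
Since $\sum_k\sqrt k\le4\sqrt{k^*}$, we have
\begin{equation}\label{eq:half}
\frac1D\sum_{r,k}150\sqrt k\le\frac{600\,W\sqrt{k^*}}{D}\le\frac12.
\end{equation}
In particular, $\beta(z)\in[-\frac12,\frac12]^m$. It remains to check the five properties.

\paragraph{Property 1.}
The Lipschitz bound follows from (\ref{eq:half}). Since $\sum_rr\le2R$, we have
$|g|\le48\sqrt{k^*}R/D\le R/2$ and $|s|\le2R/D\le R/2$.

\paragraph{Property 2.}
By Lemma~\ref{lem:smooth} and (\ref{eq:half}), the error is at most
$\frac52M^{-1/2}d(x,y)\le d(x,y)/\Lambda$.

\paragraph{Property 3.}
The random signs give $\E\beta_i(z)=0$. If $k\ge2\kappa_r(z)$, then $z\in Y_{r,k/2}$, so
$h_{r,k}(z)=0$ and $\gamma^{r,k}(z)=0$. By (\ref{eq:kappa}),
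$$\E\beta_i(z)^2\le\frac{150^2}{D^2}\sum_r\ \sum_{k<2\kappa_r(z)}k
\le\frac{C}{D^2}\sum_r\kappa_r(z)\le\frac{C\,G(z)}{D^2}.$$

\paragraph{Property 4.}
We have $\nabla s_r=0$ unless $\kappa_r(x)>k^*$ or $\kappa_r(y)>k^*$. By (\ref{eq:kappa}), this
leaves at most $8(G(x)+G(y))/k^*$ scales. Each contributes at most $27\,d(x,y)/D$ to
$\E|\nabla s|$. Finally, $1/(k^*D)\le CW^2/D^3\le C/\Lambda$.

\paragraph{Property 5.}
Choose the scale $r$ with $r\le d(x,y)<2r$. Suppose first that one of the two points is farther
than $r/25$ from $Y_{r,k^*}$. Then $|\nabla s_r|\ge r$ with probability at least $2/5$, by
Lemma~\ref{lem:parity}.

Otherwise, let $k$ be the least index such that both points are within $r/25$ of $Y_{r,k}$. One of
them is farther than $r/25$ from $Y_{r,k/2}$. By Lemma~\ref{lem:lip}, $|\nabla h_{r,k}|\ge r/10$
with probability at least $1/2$. Here $\lambda\le D\le\sqrt\Lambda$ and $\rho\le r/M$, so smoothing
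changes this increment by at most $2\delta\lambda\Lambda\le2r/\sqrt\Lambda\le r/20$.

In both cases, with probability at least $2/5$, a specific term of $g+s$ has an increment of
absolute value at least $r/(20D)\ge d(x,y)/(40D)$. Condition on everything except the sign of this
term. For at least one of the two signs, $|a+\nabla g+\nabla s|$ is at least that absolute value.
This gives probability at least $1/5$. \qed

\appendix
\section{Lower bound for probabilistic embeddings}\label{sec:lower}

We follow Lee and Naor~\cite{LN04}. Their argument uses the mean square of the stretch, while
Definition~\ref{def:prob} controls only its mean. We therefore replace the squared norm by a
convex function of linear growth.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The diamond graph of depth $0$ is one edge of length $1$. To pass from depth $j$ to depth $j+1$,
replace each edge $(a,b)$ by two paths $a,u,b$ and $a,u',b$, with edges of length $2^{-j-1}$. The
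new vertices $u$ and $u'$ are at distance $2^{-j}$. Take the largest depth $k$ for which the graph
has at most $n$ vertices, so $k=\Omega(\log n)$. This graph is series-parallel, and hence embeds
into $\ell_1$ with constant distortion~\cite{GNRS04}. So it suffices to prove the bound for the
graph metric.

Given a probabilistic embedding with distortion $D\ge1$, fix a non-contracting outcome $F$ whose
average stretch on the edges of depth $k$ is at most $D$. Starting from the edge of depth $0$,
repeatedly move to one of the four edges that replace the current edge, chosen uniformly. If the
edge at depth $j$ is $(a,b)$, put $v_j=2^j(F(b)-F(a))$. The four possible values of $v_{j+1}$ have
the form $v_j\pm\xi$ and $v_j\pm\xi'$, where $\xi-\xi'=2^{j+1}(F(u)-F(u'))$. Thus $(v_j)$ is a
martingale, and $\E\|v_j\|_1\le\E\|v_k\|_1\le D$. Since $F$ is non-contracting,
$\|\xi-\xi'\|_1\ge2$, and we may assume that $\|\xi\|_1\ge1$.

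Let $1/p=1-1/\ln N$. Then $1+1/\ln N\le p\le2$ and
$\|\cdot\|_1/e\le\|\cdot\|_p\le\|\cdot\|_1$ on $\R^N$. We use the uniform convexity
inequality~\cite{BCL94}
$$\tfrac12\bigl(\|v+\xi\|_p^2+\|v-\xi\|_p^2\bigr)\ge\|v\|_p^2+(p-1)\|\xi\|_p^2.$$
Let $\Phi(v)=\|v\|_p^2/(6D)$ if $\|v\|_p\le3D$, and $\Phi(v)=\|v\|_p-3D/2$ otherwise. Then $\Phi$
is convex and $0\le\Phi(v)\le\|v\|_1$.

Suppose that $\|v_j\|_p\le2D$. By convexity, scaling $\xi$ down to $\|\xi\|_p=1/e$ does not
increase $\Phi(v_j+\xi)+\Phi(v_j-\xi)$. After this scaling, both points lie in the region where
$\Phi$ is quadratic. Therefore
$$\tfrac12\bigl(\Phi(v_j+\xi)+\Phi(v_j-\xi)\bigr)\ge\Phi(v_j)+\frac{p-1}{6e^2D}.$$
The event $\|v_j\|_p\le2D$ has probability at least $1/2$, and the next step uses $\pm\xi$ with
probability $1/2$. In all other cases the expected change of $\Phi$ is nonnegative. Summing over
$j$ gives
$$D\ge\E\Phi(v_k)\ge\frac{k(p-1)}{24e^2D},$$
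and so $D=\Omega(\sqrt{\log n/\log N})$.
\end{proof}
\end{document}
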